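\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Delineating the Colin de Verdi\`ere Parameter:\\ Cliques Are the Only Obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
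\maketitle

\begin{abstract}
\noindent
In 1990 Colin de Verdi\`ere introduced a minor-monotone spectral parameter $\mu$ whose small values characterize planarity and linkless embeddability. A large clique minor forces $\mu$ to be large. We prove the converse: every $K_t$-minor-free graph satisfies $\mu(G)=O(t^2)$. The classical upper bounds on $\mu$ handle surfaces, apices and clique-sums but not vortices, and so they give nothing for $K_8$-minor-free graphs.

We also show that the nodal-domain arguments behind those bounds cannot handle vortices. The two parameters that capture them, $\lambda$ of van der Holst, Laurent and Schrijver and $\sigma$ of van der Holst and Pendavingh, are unbounded on the shallow-vortex grids, which exclude $K_8$. Hence neither of them is bounded by any function of $\mu$.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1990 Colin de Verdi\`ere \cite{CdV} defined a graph parameter $\mu$ through the multiplicity of the second eigenvalue of discrete Schr\"odinger operators, and proved the following.
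\begin{quote}
\textsl{The parameter $\mu$ is minor-monotone, and $\mu(G)\le 3$ if and only if $G$ is planar.}
\end{quote}
It was later shown that $\mu(G)\le4$ characterizes the linklessly embeddable graphs \cite{RST,LS}. See \cite{HLS} for a survey.

\paragraph{Clique minors.}
The \emph{Hadwiger number} $\eta(G)$ is the largest $t$ such that $K_t$ is a minor of $G$. Since $\mu(K_t)=t-1$, every graph satisfies
\begin{equation}\label{eq:lower}
\eta(G)-1\le\mu(G).
\end{equation}
It is natural to ask whether anything other than a clique minor can make $\mu$ large.

\begin{question}\label{q:main}
Is $\mu$ bounded on every proper minor-closed graph class?
\end{question}

To our knowledge this was open, even for $K_8$-minor-free graphs. We answer it positively, with a quadratic bound.

\subsection{The threshold of nodal arguments}

Graphs excluding a minor are built from surfaces, apices, clique-sums and vortices \cite{GM16,GSW}. The behaviour of $\mu$ is understood for the first three.

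\paragraph{Surfaces.}
Work of Cheng \cite{Cheng}, Besson \cite{Besson} and S\'evennec \cite{Sev}, among others, bounds the multiplicity of the second eigenvalue of a surface. The resulting bound on $\mu$ is linear in the genus. An apex vertex raises $\mu$ by at most one, and clique-sums of bounded order keep it bounded \cite{HLS}.

\paragraph{Shallow-vortex minors.}
Thilikos and Wiederrecht \cite{TW} proved that vortices are not needed for classes that exclude a minor of a \emph{shallow-vortex grid}. So Question~\ref{q:main} has a positive answer for these classes. This covers the exclusion of $K_7$ but not that of $K_8$.

\paragraph{Nodal parameters.}
The bounds for surfaces rest on the connectivity of the positive and negative parts of a second eigenfunction. Two parameters isolate this property. The linear one is $\lambda$, due to van der Holst, Laurent and Schrijver \cite{HLaS}. The topological one is $\sigma$, due to van der Holst and Pendavingh \cite{HP}. They satisfy $\mu\le\lambda+2$ \cite{Pen}, $\lambda\le\sigma$ \cite{HP} and $\mu\le\sigma$ \cite{KT}. The largest separation known to us is polynomial: Kalu\v za and Tancer \cite{KT} gave graphs with $\mu=O(q^{3/2})$ and $\sigma\ge q^2$. One might therefore hope to settle Question~\ref{q:main} by bounding $\lambda$ or $\sigma$. We show that this is impossible.

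\subsection{Notation and definitions}

Graphs are finite, simple and non-empty. A real symmetric matrix $M$ indexed by $V(G)$ is \emph{admissible} for $G$ if
\begin{itemize}
\item for distinct $v,w$ we have $M_{vw}<0$ when $vw\in E(G)$, and $M_{vw}=0$ otherwise, and
\item $M$ has exactly one negative eigenvalue, counted with multiplicity.
\end{itemize}
It has the \emph{Strong Arnold Property} if there is no non-zero symmetric matrix $Z$ with $MZ=0$ that vanishes on the diagonal and on all edges of $G$. The parameter $\mu(G)$ is the maximum of $\dim\ker M$ over admissible matrices with this property.

We call a subspace $Y\subseteq\ker M$ \emph{inert} if $x_vx_w\ge0$ for all $x\in Y$ and $vw\in E(G)$. We write $s(M)$ for the largest dimension of an inert subspace.

An assignment of vectors $\ell_v\in\R^d$ to the vertices of $G$ is \emph{valid} if, for every non-zero $y\in\R^d$, the set $\{v\mid\ip{\ell_v}{y}>0\}$ is non-empty and induces a connected subgraph. The minor-monotone parameter $\lambda(G)$ is the largest $d$ for which a valid assignment exists \cite{HLaS}. About $\sigma$ we use only that $\lambda\le\sigma$.

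The \emph{shallow-vortex grid} $\Vcal_k$ arises from the Cartesian product of a $4k$-cycle and a $k$-vertex path. If $v_1,\dots,v_{4k}$ is its first cycle, we add the edges $v_{4i-3}v_{4i-1}$ and $v_{4i-2}v_{4i}$ for $i=1,\dots,k$.

\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a constant $C$ such that $\mu(G)\le C\cdot\eta(G)^2$ for every graph $G$.
\end{theorem}

This follows from a bound that does not assume the Strong Arnold Property.

\begin{theorem}\label{thm:corank}
There is a constant $C'$ such that, for every graph $G$ and every admissible matrix $M$ for $G$,
\[
\dim\ker M\le s(M)+C'\cdot\eta(G)^2 .
\]
\end{theorem}

Stars show that the term $s(M)$ is necessary. Our last theorem shows that nodal arguments fail on the first class that the classical bounds do not cover.

\begin{theorem}\label{thm:lambda}
For every $d$ there is a $k$ such that $\lambda(\Vcal_k)\ge d$. In particular, $\lambda$ and $\sigma$ are unbounded on $K_8$-minor-free graphs.
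\end{theorem}

\subsection{Some implications of our results}

\paragraph{Separating the parameters.}
By Theorem~\ref{thm:main}, $\mu$ is bounded on the shallow-vortex grids. Theorem~\ref{thm:lambda} then gives the following.

\begin{corollary}
Neither $\lambda$ nor $\sigma$ is bounded from above by a function of $\mu$.
\end{corollary}

\paragraph{Eigenvalue multiplicities.}
Let $G$ be connected with at least two vertices. If $\theta$ is the second largest eigenvalue of its adjacency matrix $A$, then $\theta I-A$ is admissible. If $\theta$ is the second smallest eigenvalue of its Laplacian $L$, then $L-\theta I$ is admissible. So Theorem~\ref{thm:corank} and Lemma~\ref{lem:inert} below give a bound that does not depend on the number of vertices.

\begin{corollary}\label{cor:mult}
In a connected $K_t$-minor-free graph of maximum degree $\Delta$, the second largest adjacency eigenvalue and the second smallest Laplacian eigenvalue have multiplicity at most $\Delta+O(t^2)$.
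\end{corollary}

\subsection{Outline of the proof}

\paragraph{A core that cannot be packed.}
Our plan resembles the work of Paul, Protopapas, Thilikos and Wiederrecht on the Erd\H os--P\'osa property \cite{PPTW}. There, each copy of a Kuratowski-connected non-planar graph has a single non-planar core. If the copies can be neither packed nor cheaply covered, then the host graph contains a large minor of a specific form. This is proved by repeatedly carving off parts of the graph while keeping the essential part intact.

Here the core is the negative eigenvalue. It cannot be packed, since two disjoint non-adjacent subgraphs cannot both carry a negative eigenvalue. We show that a large kernel makes it expensive to cover, and then carve the graph until a clique minor appears. We take the test case $\Vcal_k$ from \cite{PPTW}. The tools are different, and no structure theorem is used.

\paragraph{The local step.}
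A basis of $\ker M$ assigns a vector to each vertex. After projecting to the unit sphere, $M$ becomes a Markov chain that moves at unit speed and has spectral gap at least one. We choose the basis so that every cap of the sphere of radius one has tiny stationary measure. Short trajectories of the chain then cross every cut often, yet two of them rarely meet.

Radial projection of spectral embeddings is used in this spirit by Lee, Oveis Gharan and Trevisan \cite{LOT}. Our choice of basis is a variant of the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. The difference is that our measure depends on the basis.

\paragraph{From local to global.}
We build a clique minor from these trajectories. The extremal argument descends from Alon, Seymour and Thomas \cite{AST} and from Plotkin, Rao and Smith \cite{PRS}. The use of a random walk to find each new branch set, which saves a logarithm, is an idea of Krivelevich and Nenadov \cite{KN}.

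\paragraph{Rerouting through a vortex.}
For Theorem~\ref{thm:lambda} we treat parallel paths as wires that carry vectors. Adjacent wires may be mixed, and only the two wires next to the vortex may cross. We show that this suffices to bring vectors in all directions to the farthest wire without losing information. A new dimension can then be attached to that wire.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists the known results we use. Section~\ref{sec:first} treats inert subspaces and proves the rerouting lemma, which is needed only for Theorem~\ref{thm:lambda}. Sections~\ref{sec:local} and~\ref{sec:global} contain the local and the global step. The theorems are derived in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusion} gives open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Markov chains}

A finite Markov chain is \emph{lazy} if it stays put with probability at least $1/2$ in every state. We use Cheeger's inequality in the following form.

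\begin{proposition}[see {\cite[Chapter 13]{LP}}]\label{prop:cheeger}
Let $P$ be a reversible transition matrix with stationary distribution $\pi>0$. Suppose that $\sum_{v\in A,w\notin A}\pi(v)P(v,w)\ge\Phi\,\pi(A)$ whenever $\pi(A)\le1/2$, where $\Phi>0$. Then the second largest eigenvalue of $P$ is at most $1-\Phi^2/2$.
\end{proposition}

\begin{observation}\label{obs:miss}
Suppose in addition that $P$ is lazy, and let $X_1,\dots,X_q$ be a stationary trajectory. Then it misses a given non-empty set $A$ with probability at most
\[
\frac{4}{\Phi^2q}\cdot\frac{1-\pi(A)}{\pi(A)} .
\]
\end{observation}

\begin{proof}
Put $\gamma=\Phi^2/2$ and $p=\pi(A)$. All eigenvalues other than the first lie in $[0,1-\gamma]$. So the number of visits to $A$ has mean $qp$ and variance at most $p(1-p)\sum_{i,j}(1-\gamma)^{|i-j|}\le 2qp(1-p)/\gamma$. Now apply Chebyshev's inequality.
\end{proof}

Let $H$ be a graph with positive edge weights $c$, and let $\nu$ be a positive probability distribution on $V(H)$. Put
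\begin{equation}\label{eq:generator}
(\Lcal\varphi)(v)=\frac1{\nu(v)}\sum_{w:\,vw\in E(H)}c_{vw}\bigl(\varphi(v)-\varphi(w)\bigr).
\end{equation}
The operator $\Lcal$ is self-adjoint on $L^2(\nu)$. The continuous-time chain that jumps from $v$ to $w$ at rate $c_{vw}/\nu(v)$ has generator $-\Lcal$ and is reversible with respect to $\nu$.

\subsection{Ring blowups}

A \emph{ring blowup} is obtained from a plane graph by replacing every vertex of one facial cycle by two adjacent twins.

\begin{proposition}[\cite{CX,TW}, see also \cite{PPTW}]\label{prop:ring}
Every ring blowup is a minor of some $\Vcal_k$. No $\Vcal_k$ has a $K_8$-minor.
\end{proposition}

\section{Preliminary results}\label{sec:first}

\subsection{Inert subspaces}

The following argument is standard in the theory of $\mu$; compare \cite{HLS}.

\begin{lemma}\label{lem:inert}
Let $M$ be admissible for $G$. If $M$ has the Strong Arnold Property, then $s(M)\le3$. If $G$ is connected with maximum degree $\Delta\ge1$, then $s(M)\le\Delta$.
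\end{lemma}

\begin{proof}
Let $Y$ be inert, let $W$ be the union of the supports of its members, and let $C_1,\dots,C_r$ be the components of $G[W]$. For an edge $vw$ of $G[W]$, the functionals $x\mapsto x_v$ and $x\mapsto x_w$ on $Y$ are non-zero and have a non-negative product. So they are positive multiples of each other. Hence there are vectors $y_i$, positive on $C_i$ and zero elsewhere, such that the restrictions of the members of $Y$ to $C_i$ are exactly the multiples of $y_i$. In particular $\dim Y\le r$.

Since $Y\subseteq\ker M$, the vector $My_i$ vanishes on $C_i$. Its support is therefore exactly the neighbourhood $N(C_i)$, which is disjoint from $W$. Thus $y_i^\top My_j=0$ for all $i,j$. Let $p$ be an eigenvector for the negative eigenvalue. The space $p^\perp$ is invariant under $M$, and $M$ is positive semidefinite on it. So every combination of the $y_i$ that is orthogonal to $p$ lies in $\ker M$.

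If $r\ge4$, there are non-zero kernel vectors $x\in\mathrm{span}(y_1,y_2)$ and $x'\in\mathrm{span}(y_3,y_4)$. Then $Z=xx'^\top+x'x^\top$ violates the Strong Arnold Property.

Now let $G$ be connected and $r\ge2$. By the Perron--Frobenius theorem we may take $p>0$. The vectors $My_i/\ip{p}{y_i}$ are all equal, so the sets $N(C_i)$ coincide. They are non-empty, which gives $r\le\Delta$.
\end{proof}

\subsection{The rerouting lemma}

We consider two kinds of \emph{moves} on vectors $r\in\R^n$.
\begin{itemize}
\item A \emph{transfer} of a fraction $\theta\in[0,1)$ from $i$ to $j$, where $|i-j|=1$, replaces $(r_i,r_j)$ by $((1-\theta)r_i,\ r_j+\theta r_i)$.
\item A \emph{swap} exchanges $r_1$ and $r_2$.
\end{itemize}
Every move is linear and invertible, and it preserves the sum of the entries.

\begin{lemma}[Rerouting lemma]\label{lem:reroute}
For every $n\ge3$ there is a finite sequence of moves with the following property. When it is applied to any non-zero $r\in\R^n$ with sum zero, the last entry is positive at some moment.
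\end{lemma}

\begin{proof}
Put $k=n-2$ and write $r=(a,a',w)$, where $w\in\R^k$ is the \emph{tail}. We first fix some data that do not depend on $r$. They express the usual rank conditions for observability and controllability of a linear system.

Let $P$ be given by $(Pw)_i=\sum_{j\ge i}w_j$. The $i$th entry of $\one^\top P^j$ is $\binom{j+i-1}{i-1}$, a polynomial in $j$ of degree $i-1$. So the rows $\one^\top P,\dots,\one^\top P^k$ are linearly independent. Let $B$ be the map on tails that transfers a fraction $\kappa$ from $w_i$ to $w_{i+1}$, for $i=k-1,\dots,1$ in this order. Put $R=B^{3k}P$, and fix $\kappa>0$ so small that $\one^\top R,\dots,\one^\top R^k$ are still independent.

The matrix $B$ is lower bidiagonal with non-zero subdiagonal entries, so $e_1,Be_1,\dots,B^{k-1}e_1$ is a basis of $\R^k$. Hence there are reals $c_1,\dots,c_{3k}$ such that the sequence $p_0=0$, $p_j=Bp_{j-1}+c_je_1$ satisfies
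\[
p_k=e_k,\qquad p_{2k}=-e_k,\qquad p_{3k}=0 .
\]

Let $\varepsilon>0$ be small. Below, $O(\cdot)$ denotes a linear function of $r$ whose norm has the stated order. A \emph{round} consists of three steps.

\smallskip\noindent\textbf{Step 1.}
For $i=n,\dots,3$, transfer the fraction $1-\varepsilon$ from $i$ to $i-1$. The tail becomes $\varepsilon Pw+O(\varepsilon^2)$ and the first entry is still $a$. As the sum is zero, the second entry becomes $\bar a=-a+O(\varepsilon)$.

\smallskip\noindent\textbf{Step 2.}
For $j=1,\dots,3k$, apply $B$ to the tail and then do the following. If $c_j\ge0$, move the amount $\sqrt\varepsilon\,c_ja$ from the first entry to the third, by a swap, a transfer and another swap. If $c_j<0$, move the amount $\sqrt\varepsilon\,|c_j|\bar a$ from the second entry to the third.

The first two entries remain multiples of $a$ and $\bar a$, by factors that do not depend on $r$ and differ from one by a term of order $\sqrt\varepsilon$. So for small $\varepsilon$ these are legal transfers, with fractions independent of $r$. After iteration $j$ the tail is
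\[
\sqrt\varepsilon\,a\,p_j+\varepsilon B^jPw+O(\varepsilon^{3/2}).
\]
In particular, the last entry is $\sqrt\varepsilon\,a+O(\varepsilon)$ after iteration $k$, and $-\sqrt\varepsilon\,a+O(\varepsilon)$ after iteration $2k$.

\smallskip\noindent\textbf{Step 3.}
Transfer the fraction $1-\varepsilon$ from $1$ to $2$, and swap.

\smallskip
Now the second entry is $\varepsilon a+O(\varepsilon^{3/2})$ and the tail is $\varepsilon Rw+O(\varepsilon^{3/2})$. The sum is still zero, so the round maps $r$ to $\varepsilon Tr+O(\varepsilon^{3/2})$, where
\[
T(a,a',w)=(-a-\one^\top Rw,\ a,\ Rw).
\]
Perform $k+1$ rounds. For $j=0,\dots,k$, round $j+1$ contains two moments at which the last entry, divided by $\varepsilon^{j+1/2}$, equals $(T^jr)_1+O(\sqrt\varepsilon)$ and $-(T^jr)_1+O(\sqrt\varepsilon)$ respectively.

Suppose that $(T^jr)_1=0$ for $j=0,\dots,k$. Then $a=0$ and $\one^\top R^jw=0$ for $j=1,\dots,k$. So $w=0$, and hence $r=0$. By compactness, $\max_j|(T^jr)_1|$ is bounded away from zero on the unit vectors with sum zero. Every sufficiently small $\varepsilon$ therefore works.
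\end{proof}

\section{The local structure theorem}\label{sec:local}

Throughout this section, $M$ is admissible for $G$, and
\[
D=\dim\ker M,\qquad s=s(M),\qquad m=D-s\ge1 .
\]
Given a basis of $\ker M$, let $\ell_v\in\R^D$ list the values of the basis vectors at $v$. Let $V^+=\{v\mid\ell_v\ne0\}$. For the vertices and edges of $G[V^+]$, put
\[
\rho_v=|\ell_v|,\qquad n_v=\ell_v/\rho_v,\qquad c_{vw}=|M_{vw}|\,\rho_v\rho_w .
\]
Sums involving $c_{vw}$ range over edges of $G[V^+]$.

\subsection{Choosing a basis}

\begin{lemma}\label{lem:basis}
The basis can be chosen so that $\sum c_{vw}|n_v-n_w|^2>0$ and, for every unit vector $y$,
\[
\sum c_{vw}\ip{n_v-n_w}{y}^2\ \le\ \frac2m\sum c_{vw}|n_v-n_w|^2 .
\]
\end{lemma}

\begin{proof}
Start with any basis. For a positive semidefinite $D\times D$ matrix $A$, define
\[
\mathcal E(A)=\sum_{vw\in E(G)}|M_{vw}|\Bigl(\sqrt{\ell_v^\top A\ell_v}\,\sqrt{\ell_w^\top A\ell_w}-\ell_v^\top A\ell_w\Bigr).
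\]
This function is continuous and homogeneous of degree one. By the Cauchy--Schwarz inequality it is non-negative and satisfies $\mathcal E(A+A')\ge\mathcal E(A)+\mathcal E(A')$. So it is monotone in the positive semidefinite order.

For the kernel vector $x_v=\ip{\ell_v}{y}$, we have $\mathcal E(yy^\top)=\sum|M_{vw}|(|x_vx_w|-x_vx_w)$. By the definition of $s$, every $(s+1)$-dimensional subspace of $\R^D$ contains a unit vector $y$ for which this is positive. So $\mathcal E$ is positive on all orthogonal projections of rank $s+1$. By compactness it is at least some $c_0>0$ on all of them. Consequently, if $A$ has eigenvalues $a_1\ge\dots\ge a_D>0$, then
\[
\mathcal E(A)\ge c_0\,a_{s+1}\qquad\text{and}\qquad\det A\le(\tr A)^s\,a_{s+1}^m .
\]
For positive definite $A$ we thus have
\[
F(A):=\frac{\mathcal E(A)^m\,(\tr A)^{s+1}\,\tr(A^{-1})}{\det A}\ \ge\ c_0^m\,\tr A\,\tr(A^{-1}).
\]
The function $F$ is invariant under scaling. On the matrices of trace one, it tends to infinity as $A$ approaches a singular matrix. So $F$ attains its minimum at some positive definite $A$.

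Change the basis by replacing every $\ell_v$ with $A^{1/2}\ell_v$. From now on $\rho$, $n$ and $c$ refer to the new basis, while $\mathcal E$ and $F$ keep their meaning. Fix a unit vector $y$ and put
\[
A_\tau=A^{1/2}(I-\tau yy^\top)A^{1/2},\qquad\varphi_v=\ip{n_v}{y}.
\]
Edges with an end outside $V^+$ contribute nothing to $\mathcal E$, so
\[
\mathcal E(A_\tau)=\sum c_{vw}\Bigl(\sqrt{1-\tau\varphi_v^2}\,\sqrt{1-\tau\varphi_w^2}-\ip{n_v}{n_w}+\tau\varphi_v\varphi_w\Bigr).
\]
At $\tau=0$ this has the positive value $\frac12\sum c_{vw}|n_v-n_w|^2$ and the derivative $-\frac12\sum c_{vw}(\varphi_v-\varphi_w)^2$. Write $-\omega$ for its logarithmic derivative at zero. We must show that $\omega\le2/m$.

At $\tau=0$, the logarithmic derivative of $\tr A_\tau$ is negative, that of $\tr(A_\tau^{-1})$ is $y^\top A^{-1}y/\tr(A^{-1})\le1$, and that of $1/\det A_\tau$ is $1$. As $A$ minimizes $F$, we get $0\le-m\omega+2$.
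\end{proof}

\subsection{A Markov chain on the sphere}

\begin{lemma}\label{lem:chain}
There are a minor $H$ of $G$, an operator $\Lcal$ on $H$ of the form \eqref{eq:generator} with distribution $\nu$, and unit vectors $n_v\in\R^D$ for $v\in V(H)$, such that:
\begin{enumerate}
\item[(a)] all eigenvalues of $\Lcal$ on the orthogonal complement of the constants are at least $1$;
\item[(b)] for every $y$, the function $\varphi(v)=\ip{n_v}{y}$ satisfies $\Lcal\varphi=\varphi$;
\item[(c)] for every unit vector $y$, we have $\nu(\{v\mid|n_v-y|\le1\})\le8/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the basis from Lemma~\ref{lem:basis}. For $v\in V^+$ put
\[
\nu(v)=\tfrac12\sum_wc_{vw}|n_v-n_w|^2=\sum_wc_{vw}\bigl(1-\ip{n_v}{n_w}\bigr).
\]
Scale $M$ so that $\nu(V^+)=\sum c_{vw}|n_v-n_w|^2=1$.

Let $N=(\rho_vM_{vw}\rho_w)_{v,w\in V^+}$. It is congruent to a principal submatrix of $M$, so it has at most one negative eigenvalue. The kernel equations give $\sum_wN_{vw}n_w=0$. Taking the inner product with $n_v$ yields $N_{vv}=\sum_wc_{vw}-\nu(v)$. Therefore
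\begin{equation}\label{eq:N}
(N\varphi)(v)=\sum_wc_{vw}\bigl(\varphi(v)-\varphi(w)\bigr)-\nu(v)\varphi(v).
\end{equation}
For a unit vector $y$, the function $\varphi(v)=\ip{n_v}{y}$ lies in $\ker N$. By Lemma~\ref{lem:basis},
\[
\sum_v\nu(v)\ip{n_v}{y}^2=\sum c_{vw}\ip{n_v-n_w}{y}^2\le\frac2m .
\]
Since $|n_v-y|\le1$ means $\ip{n_v}{y}\ge1/2$, this gives (c).

To make $\nu$ positive, contract all edges $vw$ of $G[V^+]$ with $n_v=n_w$. Add up the masses of identified vertices and the weights of parallel edges. Then delete the isolated vertices, which are now exactly the vertices of mass zero. Let $H$ be the resulting minor.

The quadratic form that \eqref{eq:N} defines on $H$ is a restriction of that of $N$. So it has at most one negative eigenvalue, and hence so does $\Lcal-I$. The constants account for this eigenvalue, which proves (a). Summing the equations $(N\varphi)(v)=0$ over each contracted set proves (b). Property (c) is unaffected.
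\end{proof}

\subsection{Finding a walk system}

Let $H$ be a graph, $\nu$ a positive probability distribution on $V=V(H)$, and $\Pi$ a measure on the finite walks of $H$. Write $\Pi(A,A')$ for the measure of the walks that start in $A$ and end in $A'$. For $S\subseteq V$ define
\[
\load(S)=\nu(S)+\Pi(\{\text{walks that meet }S\}).
\]
This function is monotone and subadditive. It plays the role of the cost of using $S$ in a cover. We call $(\nu,\Pi)$ an \emph{$(\alpha,\delta)$-walk system} if:
\begin{enumerate}
\item[(W1)] $\Pi$ is invariant under reversal, every one-vertex walk has positive measure, and $\Pi(\{v\},V)\le\nu(v)$ for all $v$;
\item[(W2)] $\Pi(A,V\setminus A)\ge\alpha\,\nu(A)\,\nu(V\setminus A)$ for all $A\subseteq V$;
\item[(W3)] the vertex set of every walk of positive measure has load at most $\delta$.
\end{enumerate}

\begin{theorem}\label{thm:local}
Some minor of $G$ has a $(2^{-15},48/m)$-walk system.
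\end{theorem}

\begin{proof}
Take $H$, $\nu$ and $\Lcal$ from Lemma~\ref{lem:chain}. Run the continuous-time chain $(X_t)$ from the distribution $\nu$ for time $\tau=2^{-13}$. The visited vertices form a random walk in $H$, whose law is invariant under reversal.

In this proof the \emph{distance} between $v$ and $w$ means $|n_v-n_w|$. A walk is \emph{good} if each of its vertices is within distance $1/2$ of one of its two ends. Let $\Pi$ be the restriction of the above law to good walks. Then (W1) holds.

For (W3), let $W$ be a good walk and let $S$ be the set of vertices within distance one of an end of $W$. By (c), $\nu(S)\le16/m$. All vertices of $W$ lie in $S$, and every good walk that meets $W$ has an end in $S$. So the load of $W$ is at most $3\nu(S)\le48/m$.

For (W2) we first bound the probability of a bad walk. Start the chain at $v$ and put
\[
g(w)=\tfrac12|n_w-n_v|^2=1-\ip{n_w}{n_v}.
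\]
By (b), $-\Lcal g\le1$. Let $\xi$ be the first time at which the chain is at distance more than $1/4$ from $v$. Dynkin's formula gives $\mathbb E\,g(X_{\min(\xi,\tau)})\le\tau$. Since $g(X_\xi)>1/32$, we get $\Pr[\xi\le\tau]\le32\tau$.

If the walk is bad, then $\xi\le\tau$, and afterwards the chain moves to distance more than $1/4$ from $X_\xi$ by time $\tau$. By the strong Markov property, this has probability at most $(32\tau)^2$, from any starting vertex.

Now let $A\subseteq V$ and $z=\nu(A)\nu(V\setminus A)$. By (a),
\[
\Pr[X_0\in A,\ X_\tau\notin A]=\ip{\one_A}{(I-e^{-\tau\Lcal})\one_A}_{\nu}\ge(1-e^{-\tau})z\ge\tau z/2 .
\]
By reversibility, the bad walks from $A$ to $V\setminus A$ have measure at most
\[
1024\,\tau^2\min\{\nu(A),\nu(V\setminus A)\}\le2048\,\tau^2z=\tau z/4 .
\]
Hence $\Pi(A,V\setminus A)\ge\tau z/4=2^{-15}z$.
\end{proof}

\section{From local to global}\label{sec:global}

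\begin{theorem}\label{thm:global}
Let $0<\alpha\le1$. If $H$ has an $(\alpha,\delta)$-walk system, then
\[
\eta(H)\ge\Bigl\lfloor\frac{\alpha^2}{1536\sqrt\delta}\Bigr\rfloor .
\]
\end{theorem}

\begin{proof}
Put $V=V(H)$ and
\[
\beta=\alpha/8,\qquad b=3\sqrt\delta/\beta,\qquad t=\lfloor\beta/(8b)\rfloor .
\]
Then $t$ is the claimed bound. Suppose that $t\ge1$ and that $H$ has no $K_t$-minor. Note that $b\le\beta/8$ and $\delta=\beta^2b^2/9\le b$. By (W1) and (W3), every vertex has load at most $\delta$.

For $K\subseteq V$, let $\Pi_K(A,A')$ be the measure of the walks from $A$ to $A'$ that stay inside $K$. Consider triples $(K,U,\Bcal)$, where $U\subseteq K\subseteq V$ and $\Bcal$ is a family of disjoint, connected, pairwise adjacent subsets of $V\setminus K$. Necessarily $|\Bcal|<t$. For $B\in\Bcal$, let $f(B)$ be the measure of the walks that start in $U$, leave $K$, and have their first vertex outside $K$ in $B$. The triple is a \emph{configuration} if:
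\begin{enumerate}
\item[(C1)] every vertex outside $K$ with a neighbour in $K$ lies in a member of $\Bcal$;
\item[(C2)] $\nu(U)\ge1/4$ and $\Pi_K(U,V\setminus U)\le\beta\,\nu(V\setminus U)$;
\item[(C3)] $f(B)\le2b$ for every $B\in\Bcal$.
\end{enumerate}
The triple $(V,V,\emptyset)$ is a configuration. Choose one with $|K|+|U|$ minimum and, subject to this, with $|\Bcal|$ minimum.

\medskip\noindent\textbf{Claim 1.} \emph{$\nu(U)\ge3/4$.}

\smallskip
By (W2) and (C2), $\Pi(U,V\setminus U)\ge2\beta\,\nu(V\setminus U)$, and at most $\beta\,\nu(V\setminus U)$ of this comes from walks inside $K$. By (C1), each of the other walks is counted by some $f(B)$. Thus $\beta\,\nu(V\setminus U)\le2bt\le\beta/4$.

\medskip\noindent\textbf{Claim 2.} \emph{If $A\subseteq U$ and $\nu(A)\le\nu(U)/2$, then $\Pi_K(A,U\setminus A)\ge\beta\,\nu(A)$.}

\smallskip
Otherwise $A\neq\emptyset$. Put $U'=U\setminus A$. Then $\nu(U')\ge3/8$ and
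\[
\Pi_K(U',V\setminus U')\le\Pi_K(U,V\setminus U)+\Pi_K(U',A)\le\beta\,\nu(V\setminus U').
\]
No value $f(B)$ increases, so $(K,U',\Bcal)$ is a smaller configuration.

\medskip\noindent\textbf{Carving.}
Let $Z\subseteq K$ be non-empty with $\load(Z)\le b$. To \emph{carve} $Z$ means to replace $K$ and $U$ by $K\setminus Z$ and $U\setminus Z$. This preserves (C2). Indeed, $\nu(U\setminus Z)\ge3/4-b\ge1/4$, and a walk inside $K\setminus Z$ that ends outside $U\setminus Z$ also ends outside $U$. Carving increases none of the values $f(B)$. Moreover, the walks whose first vertex outside $K\setminus Z$ lies in $Z$ have measure at most $b$.

\medskip\noindent\textbf{Claim 3.} \emph{$f(B)>b$ for every $B\in\Bcal$.}

\smallskip
If $B$ had no neighbour in $K$, we could remove it from $\Bcal$. So let $v\in K$ be a neighbour of $B$. If $f(B)\le b$, then carving $\{v\}$ and replacing $B$ by $B\cup\{v\}$ gives a smaller configuration.

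\medskip\noindent\textbf{Claim 4.} \emph{There is a non-empty connected set $Z\subseteq K$ with $\load(Z)\le b$ that is adjacent to every member of $\Bcal$.}

\smallskip
Define a Markov chain on $U$ by
\[
P(v,w)=\frac{\Pi_K(\{v\},\{w\})}{2\nu(v)}\qquad(v\ne w),
\]
staying at $v$ with the remaining probability. It is lazy and reversible with respect to $\pi=\nu/\nu(U)$. By Claim 2, it satisfies the hypothesis of Proposition~\ref{prop:cheeger} with $\Phi=\beta/2$. Let $J$ be the graph on $U$ that joins distinct $v,w$ when $P(v,w)>0$. By Claim 2 and (W1), the outer neighbourhood $N_J(A)$ satisfies
\begin{equation}\label{eq:expand}
\pi(N_J(A))\ge\beta\,\pi(A)\qquad\text{whenever }\pi(A)\le1/2 .
\end{equation}

Fix $B\in\Bcal$. Let $A_0$ be the set of starting vertices of the walks of positive measure counted by $f(B)$. By Claim 3 and (W1), $\pi(A_0)\ge b$. Let $A_r$ be the set of vertices within distance $r$ of $A_0$ in $J$.

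If $\pi(A_r)\le1/2$, then \eqref{eq:expand} gives $\pi(A_{r+1})\ge(1+\beta)\pi(A_r)$. Otherwise, applying \eqref{eq:expand} to $U\setminus A_{r+1}$ gives $(1+\beta)(1-\pi(A_{r+1}))\le1-\pi(A_r)$. By induction,
\[
\frac{1-\pi(A_r)}{\pi(A_r)}\le\frac{(1+\beta)^{-r}}b .
\]

Let $X_1,\dots,X_q$ be a stationary trajectory with $q=\lceil1/b\rceil$. Let $d_B$ be the distance in $J$ from $\{X_1,\dots,X_q\}$ to $A_0$. We have $d_B>r$ exactly when the trajectory misses $A_r$. By Observation~\ref{obs:miss},
\[
\mathbb E\,d_B\le\sum_{r\ge0}\frac{16}{\beta^2}(1+\beta)^{-r}\le\frac{32}{\beta^3}.
\]
So we may fix a trajectory of positive probability with $\sum_{B\in\Bcal}d_B\le32t/\beta^3$.

Every edge of $J$ is realized by a walk of positive measure inside $K$. Let $Z$ consist of
\begin{itemize}
\item the vertex $X_1$, and one such walk for each step with $X_{i+1}\ne X_i$;
\item for each $B$, one such walk for each edge of a shortest path in $J$ from the trajectory to the set $A_0$ of $B$;
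\item for each $B$, the initial segment inside $K$ of a walk of positive measure that starts at the end of this path and is counted by $f(B)$.
\end{itemize}
Then $Z\subseteq K$ is connected and adjacent to every $B\in\Bcal$. The number of walks used is at most
\[
q+t+\frac{32t}{\beta^3}\le\frac2b+\frac{33}{8\beta^2b}\le\frac7{\beta^2b}.
\]
By (W3), $\load(Z)\le7\delta/(\beta^2b)=7b/9$. This proves Claim 4.

\medskip
Finally, carve $Z$ and add it to $\Bcal$. The result is a smaller configuration, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of the upper bounds}

\begin{proof}[Proof of Theorems~\ref{thm:corank} and~\ref{thm:main}]
Let $M$ be admissible for $G$, and assume that $m=\dim\ker M-s(M)\ge1$. By Theorems~\ref{thm:local} and~\ref{thm:global},
\[
2\eta(G)\ge\eta(G)+1>\frac{2^{-30}}{1536}\sqrt{\frac m{48}} .
\]
Hence $m\le2^{89}\eta(G)^2$, which proves Theorem~\ref{thm:corank}. If $M$ has the Strong Arnold Property, then $s(M)\le3$ by Lemma~\ref{lem:inert}. So Theorem~\ref{thm:main} holds with $C=2^{90}$.
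\end{proof}

\subsection{Proof of the lower bound}

Each of the following operations turns a valid assignment into a valid assignment.
\begin{enumerate}
\item[(O1)] Multiply the vector of a vertex by a positive scalar.
\item[(O2)] Add a vertex whose vector is a non-negative combination of the vectors of its neighbours.
\item[(O3)] Call a vertex set $S$ \emph{full} if for every non-zero $y\in\R^d$ some $v\in S$ has $\ip{\ell_v}{y}>0$. Add two vertices $z^+$ and $z^-$, each adjacent to all vertices of a full set. View $\R^d$ as a subspace of $\R^{d+1}$, and give them the vectors $e_{d+1}$ and $-e_{d+1}$.
\end{enumerate}
For (O2), the new vertex has a positive neighbour whenever it is positive. For (O3), consider a non-zero $(y,y')\in\R^d\times\R$. If $y=0$, the positive set is a single vertex. Otherwise the old positive set is non-empty, connected, and adjacent to both new vertices.

\begin{proof}[Proof of Theorem~\ref{thm:lambda}]
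For every $d\ge2$ we construct a graph with a valid assignment in $\R^d$ and a \emph{frontier}. This is a sequence $v_1,\dots,v_n$ of at least three distinct vertices whose vectors span $\R^d$ and sum to zero.

We also maintain a drawing in the closed upper half-plane, growing from left to right. Certain disjoint pairs of vertices are each drawn at a single point of the horizontal axis. Apart from these identifications, the drawing is plane and avoids the axis. The frontier vertices are accessible from the right by disjoint rays that avoid the rest of the drawing, with $v_1$ lowest and $v_n$ highest. For $d=2$ we take a triangle whose three vectors span $\R^2$ and sum to zero.

The moves of Lemma~\ref{lem:reroute} can be carried out on the frontier as follows.
\begin{itemize}
\item To transfer the fraction $\theta$ from $i$ to $j$, add a vertex adjacent to $v_i$ and $v_j$ with vector $\ell_{v_j}+\theta\ell_{v_i}$. Draw it on the ray of $v_j$ and let it replace $v_j$ in the frontier. Then multiply $\ell_{v_i}$ by $1-\theta$.
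\item To swap, attach to each of $v_1$ and $v_2$ a pendant path with two new vertices, which carry the same vector as the vertex they are attached to. Draw the middle vertices of the two paths at one new point of the axis, where the paths cross. Their ends, in the exchanged order, become the first two frontier vertices.
\end{itemize}
By (O1) and (O2) the assignment stays valid. Since moves are invertible and preserve the sum, we again have a frontier. The properties of the drawing are preserved.

Carry out the sequence given by Lemma~\ref{lem:reroute} twice. Let $S^+$ and $S^-$ be the sets of vertices that occupy the last position of the frontier at some moment of the first and of the second run, respectively. For non-zero $y\in\R^d$, the vector $(\ip{\ell_{v_i}}{y})_{i\le n}$ is non-zero and has sum zero at the start of each run. So both sets are full.

Apply (O3), joining $z^+$ to $S^+$ and $z^-$ to $S^-$. The vertices of $S^+$, followed by those of $S^-$, appear from left to right along the top of the drawing. So we can draw $z^+$ and $z^-$ above them, with the ray of $z^+$ passing over $z^-$. Then $v_1,\dots,v_n,z^-,z^+$ is a frontier in dimension $d+1$. This completes the construction.

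Finally, add a cycle that runs along the axis through all the identified points and closes below it. If there are fewer than three such points, first add further ones. This cycle bounds a face of the resulting plane graph, and our graph is a subgraph of the corresponding ring blowup. Proposition~\ref{prop:ring} and the minor-monotonicity of $\lambda$ give $\lambda(\Vcal_k)\ge d$ for some $k$. The last assertion follows from the same proposition and $\lambda\le\sigma$.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

\subsection{Universal obstructions}

By \eqref{eq:lower} and Theorem~\ref{thm:main}, $\mu$ is bounded on a minor-closed class if and only if the class excludes a clique. In the terminology of \cite{PPTW}, the cliques form a universal obstruction for $\mu$. Theorem~\ref{thm:lambda} shows that this is false for $\lambda$ and $\sigma$. It proves the ``only if'' direction of the following statement, and we leave the other direction open.

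\begin{conjecture}
Each of $\lambda$ and $\sigma$ is bounded on a minor-closed class if and only if the class excludes some shallow-vortex grid.
\end{conjecture}

\subsection{Going below the quadratic bound}

We have not tried to optimize the constants, and we do not know whether the exponent $2$ is best possible. Lowering it would have strong consequences. Graphs of Euler genus $g\ge1$ have $\eta=O(\sqrt g)$. So Theorem~\ref{thm:main} recovers the classical bound $\mu=O(g)$, and any smaller exponent would make that bound polynomially sublinear. Likewise, $n$-vertex graphs of bounded degree have $\eta=O(\sqrt n)$. A smaller exponent in Corollary~\ref{cor:mult} would therefore improve by a polynomial factor the multiplicity bound $O(n/\log\log n)$ of Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}.

\end{document}
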